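\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Opposite fishtails and homotopy $4$-spheres]{Opposite fishtails and the homotopy $4$-spheres of Miyazawa and Yoshikawa}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Miyazawa's homotopy $4$-sphere, the double cover of $S^4$ branched along the roll-spun $(-2,3,7)$ pretzel knot, is diffeomorphic to $S^4$. This answers a question of Miyazawa and of Hughes, Kim and Miller.

The same method shows that a homotopy $4$-sphere is standard if it contains a fibered $2$-knot whose fiber has fundamental group $Q_8\times\Z/n$, with $n>1$ odd. It follows that every $2$-knot group with finite commutator subgroup belongs to a smooth fibered knot in the standard $S^4$. The tool is a light bulb theorem for invariant tori, proved by moving two fishtail handles of opposite sign.
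\end{abstract}

\maketitle

\section{Introduction}

One of the few general ways to recognize the $4$-sphere comes from work of Fintushel \cite{Fi1,Fi2} and Pao \cite{Pa}, combined with Perelman's proof of the Poincar\'e Conjecture:

\begin{thm}[Fintushel, Pao]\label{thm:FP}
A smooth homotopy $4$-sphere with a smooth effective circle action is diffeomorphic to $S^4$.
\end{thm}

\noindent Many homotopy spheres narrowly miss this hypothesis. They are made from a manifold with a circle action by surgery on a loop, but the loop is not invariant, so the action is lost. The present paper gives a way to find a new action, and applies it to two families whose smooth type has been in question.

The first family is Miyazawa's. His exotic projective planes in $S^4$ are built from the roll-spin $\rho P$ of the $(-2,3,7)$ pretzel knot $P$. He showed that the double covers of $S^4$ branched along connected sums of copies of $\rho P$ are homotopy spheres, whose covering involutions preserve no metric of positive scalar curvature, and he left open whether these spheres are standard \cite[Theorem 1.7]{Mi}. Hughes, Kim and Miller \cite{HKM} proved that they become standard after a connected sum with $\CP^2$. They also showed that the double branched cover of the $m$-twist roll-spin $\tau^m\rho P$ is $S^4$ when $m\equiv 2$ or $3 \pmod 4$. Miyazawa's case $m=0$ is their Question 1.4; see also \cite{JT}. (Kang, Park and Taniguchi \cite{KPT}, who needed a similar involution on the standard sphere, obtained one from a Cappell--Shaneson knot.) We show that the cover is $S^4$ for every $m$, so all of Miyazawa's spheres are standard (Corollary~\ref{cor:miyazawa}). More generally, if $p/q$ surgery on a knot $K$ is a lens space, then the $d$-fold cyclic branched cover of $\tau^m\rho^qK$ is $S^4$ whenever $m\equiv p\pmod d$ (Theorem~\ref{thm:covers}).

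The second family is more than four decades old. Hillman listed the possible $2$-knot groups with finite commutator subgroup, and Yoshikawa \cite{Yo} realized all of them; see \cite[Chapter 15]{Hi} and \cite{PS}. Most come from twist-spun knots. The exceptions have commutator subgroup $Q_8\times\Z/n$, where $Q_8$ is the quaternion group and $n>1$ is odd, and for these the construction gives fibered knots only in homotopy spheres. Kanenobu \cite{Ka} and Teragaito \cite{Te} found examples in the standard sphere for several small $n$, and Jab\l onowski \cite{Ja} has recently treated a further prism case. We show that for every $n$, every homotopy sphere containing such a fibered knot is standard (Theorem~\ref{thm:prism}).

The starting point is an idea from the last section of Gompf, Scharlemann and Thompson \cite{GST}; see also \cite{Go}. A $2$-handle attached to a circle in a torus, with framing $\pm1$ relative to the torus, forms a fishtail neighborhood. Carrying the handle around the torus changes the description of a $4$-manifold without changing the manifold. Our homotopy spheres contain two such handles, of opposite sign (Section~\ref{sect:fishtails}). We carry them to the two edges of a band in the orbit space, where their framings cancel, and this allows the band to pass through itself (Section~\ref{sect:sleeves}). A calculation in the knot group then shows that, under a hypothesis on $\pi_1$, such moves generate all crossing changes (Section~\ref{sect:crossings}). After enough crossing changes a circle action appears, and Theorem~\ref{thm:FP} applies (Theorem~\ref{thm:standard}).

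All manifolds and maps in the arguments below are smooth. We use freely that homotopic arcs or circles in a $4$-manifold are isotopic, and that diffeomorphisms of $T^3$ are isotopic to linear ones.

\section{Surgery on a meridian and a pair of fishtails}\label{sect:fishtails}

Suppose $T$ is a closed connected oriented surface in an oriented $4$-manifold $Q$. A meridian of $T$, pushed outside a tubular neighborhood $\nu T$, has two normal framings. So there are two ways to do surgery on it, and $\nu T$ survives both. To describe the results, let $S_0=S^2\times S^2$, let $S_1$ be the twisted $S^2$-bundle over $S^2$, and let $F$ denote a fiber of either.

\begin{lemma}\label{lemma:sum}
The two surgeries on a meridian of $T$ yield the pairs $(Q,T)\#(S_\epsilon,F)$, $\epsilon=0,1$. Moreover
$$(Q,T)\#(S_1,F)\cong (Q,T)\#(\CP^2,\CP^1)\#(\overline{\CP}{}^2,\CP^1),$$
where the two sums on the right may be taken at any two points of $T$.
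\end{lemma}

\begin{proof}
Write $(Q,T)=(Q,T)\#(S^4,S^2)$ with $S^2$ unknotted, and do the surgery in the second summand. It replaces the exterior $S^1\times B^3$ of $S^2$ by $D^2\times S^2$. The result is an $S^2$-bundle over $S^2$ with the unknot as a fiber, and the two framings give the two bundles.

Blowing up $\CP^2$ at a point of a line turns the line into a fiber of $S_1$. This gives the displayed formula. Since $T$ is connected, the points at which the sums are taken can be moved anywhere by an isotopy of the pair.
\end{proof}

A sum with $(\pm\CP^2,\CP^1)$ changes the exterior of $T$ by attaching a $2$-handle to a meridian with framing $\pm1$. For any embedded circle $\alpha\subset T$, the meridians over $\alpha$ sweep out a torus, and sliding the point of the sum along $\alpha$ carries the handle around that torus. This is the fishtail motion of \cite{GST}. The content of Lemma~\ref{lemma:sum} is that the surgery with $\epsilon=1$ supplies two such handles, which can be moved independently.

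We will use the following notation through the end of Section~\ref{sect:standard}.
\begin{enumerate}
\item $Q$ is a closed connected oriented $4$-manifold with an effective circle action. The action has no fixed points, and its non-free orbits, if any, form a disjoint union of tori. The class of a free orbit is $s$.
\item $M=Q/S^1$ is the orbit space, a closed oriented $3$-manifold. The non-free orbits form a link $\Lambda\subset M$, and $M^\circ=M-\Lambda$. Over $M^\circ$, the manifold $Q$ is a principal circle bundle.
\item If a component of $\Lambda$ has isotropy of order $w$, the $w$-th power of its meridian is an {\em exceptional loop}. It is the projection of a meridian of the corresponding torus in $Q$.
\item $\pi=\pi_1(Q)/\langle s\rangle$. Equivalently, $\pi$ is the quotient of $\pi_1(M^\circ)$ by the normal closure of the exceptional loops.
\item For an oriented knot $K\subset M^\circ$, the torus $T_K\subset Q$ is its preimage, and $Q_\epsilon(K)$ is the pair $(Q,T_K)\#(S_\epsilon,F)$.
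\end{enumerate}

Our first goal is this:

\begin{thm}\label{thm:lightbulb}
Suppose $K$ and $K'$ are knots that are homotopic in $M^\circ$, and the class of $K$ generates $\pi$. Then the pairs $Q_\epsilon(K)$ and $Q_\epsilon(K')$ are diffeomorphic, for both $\epsilon=0$ and $\epsilon=1$.
\end{thm}

For $\epsilon=0$ this is a form of the familiar light bulb trick, and the hypothesis on $\pi$ is not needed. The point is the case $\epsilon=1$, where the evident dual spheres of the torus have odd square.

\section{How two fishtails can help move a band}\label{sect:sleeves}

An {\em $r$-strand sleeve} for $K$ is an embedding $v:I\times D^2\to M^\circ$ with $v^{-1}(K)=I\times Z$, where $Z$ consists of $r$ interior points of $D^2$. Only $r=1,2$ will occur. Two strands may be oriented in the same direction or in opposite directions. A {\em lift} of $v$ is an equivariant embedding $\tilde v:S^1\times I\times D^2\to Q$ covering $v$. Its {\em framed core} is the arc $\tilde v(\{1\}\times I\times\{0\})$, with the normal framing given by $\tilde v$.

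\begin{defin}\label{def:move}
Let $v$ be a sleeve for $K$. Let $a$ be either empty or an arc that runs from the side $v(I\times\partial D^2)$ to this same side or to $\Lambda$, and is otherwise disjoint from $\im v\cup K\cup\Lambda$. Let $N$ be a regular neighborhood of $\im v\cup a$, taken relative to the end disks of $v$, so that these lie in $\partial N$ and $K\cap N=v(I\times Z)$.

Suppose $v^*:I\times D^2\to N-\Lambda$ is an embedding that agrees with $v$ near the ends and otherwise lies in $\inter N$. Suppose $v$ and $v^*$ have lifts that agree near the ends, and whose framed cores are isotopic in the preimage of $N$, relative to a neighborhood of their endpoints. Then replacing $v(I\times Z)$ by $v^*(I\times Z)$ is a {\bf sleeve move} on $K$ with {\bf support} $N$.
\end{defin}

\begin{lemma}\label{lemma:examples}
Each of the following is a sleeve move.
\begin{enumerate}
\item Put two full twists, of the same sign, into a sleeve.
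\item Push one part of a sleeve along an arc $a$ and through another part of the same sleeve.
\item Reroute part of a sleeve out along an arc $a$ to $\Lambda$, around an exceptional loop, and back again, adding one full twist to the sleeve if necessary.
\end{enumerate}
\end{lemma}

\begin{proof}
Framings of an arc in a $4$-manifold, fixed at the ends, differ by elements of $\pi_1(SO(3))=\Z/2$. A full twist in the sleeve represents the generator. This proves (1).

In (2) the two sleeves are joined by a regular homotopy in $N$, whose core has a single double point at a single moment. Lift this homotopy, keeping it fixed near the ends. After a small change of the lift, the two points of the lifted core over the double point are different points of the same orbit. The framed cores then move by an isotopy.

In (3) the exceptional loop lifts to a loop that is null-homotopic in the preimage of $N$. So the lifts can be chosen to have homotopic, hence isotopic, cores. A full twist corrects the framing if it is wrong.
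\end{proof}

The next argument trades a circle's worth of arcs for a single arc. This device is related to Moishezon's treatment of logarithmic transformations and to the round handles of Baykur and Sunukjian \cite{BS}. The way we remove intersections is Norman's trick \cite{No}.

\begin{prop}\label{prop:move}
If $K^*$ is obtained from $K$ by a move on a sleeve with $1+\epsilon$ strands, then $Q_\epsilon(K^*)\cong Q_\epsilon(K)$.
\end{prop}

\begin{proof}
Let $V=S^1\times I\times D^2$ and $A=S^1\times I\times Z$. The disk $D=\{(-1,\frac12)\}\times D^2$ meets $A$ transversely in $1+\epsilon$ points. At these points, take the connected sum of $(V,A)$ with $(S_0,F)$ if $\epsilon=0$, and with $(\CP^2,\CP^1)$ and $(\overline{\CP}{}^2,\CP^1)$ if $\epsilon=1$. Call the result $(\hat V,\hat A)$. Let $\tilde v,\tilde v^*$ be the lifts in Definition~\ref{def:move}. By Lemma~\ref{lemma:sum}, $Q_\epsilon(K)$ is obtained from $(Q,T_K)$ by replacing $\tilde v(V,A)$ with $(\hat V,\hat A)$. The same holds for $K^*$ and $\tilde v^*$.

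Each new summand contains a sphere that meets the given sphere transversely in one point. It has square $0$ in $S_0$, square $+1$ in $\CP^2$, and square $-1$ in $\overline{\CP}{}^2$. Form the sums at these intersection points, matching the transverse spheres with $D$. Then $D$ becomes a disk $\hat D\subset\hat V$ that is disjoint from $\hat A$. In both cases the squares add up to zero, so the product framing of $\partial D$ extends over $\hat D$. Thus, for a small disk $\Delta\subset S^1\times I$ about $(-1,\frac12)$, the inclusion of $\Delta\times\partial D^2$ extends to an embedding
$$\Delta\times D^2\to\hat V-\hat A$$
onto a tubular neighborhood of $\hat D$.

Let $B$ be the closed complement of this neighborhood in $\hat V$, and let
$$H=(S^1\times I-\inter\Delta)\times D^2\subset V.$$
The embedding identifies $\partial B$ with $\partial H$. When $\hat V$ is glued in, the neighborhood of $\hat D$ is attached exactly as $\tilde v(\Delta\times D^2)$ was. Therefore $Q_\epsilon(K)$ is obtained from $(Q,T_K)$ by replacing $\tilde v(H,A)$ with $(B,\hat A)$. Likewise $Q_\epsilon(K^*)$ is obtained by replacing $\tilde v^*(H,A)$ with the same pair, by the same identification. So it suffices to find a diffeomorphism $\Phi$ of $Q$ such that $\Phi\circ\tilde v=\tilde v^*$ on $H$, and $\Phi$ is the identity on the common part $T_K-\tilde v(A)$ of the two tori.

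The surface $S^1\times I-\inter\Delta$ is a regular neighborhood of $(S^1\times\partial I)\cup(\{1\}\times I)$. Hence $H$ can be shrunk within itself, by an isotopy fixed near its ends $S^1\times\partial I\times D^2$, into the union of thin collars of the ends and a thin neighborhood of $\{1\}\times I\times\{0\}$. The two lifts agree on the collars. Their framed cores are isotopic, and the moving part of this isotopy misses the collars if they are thin enough. By uniqueness of tubular neighborhoods, $\tilde v|H$ and $\tilde v^*|H$ are isotopic in the preimage of $N$, by an isotopy fixed near the ends. The moving part is disjoint from the closure of $T_K-\tilde v(A)$, so isotopy extension gives $\Phi$.
\end{proof}

A neighborhood of all but a short arc of $K$ is a $1$-strand sleeve, and any crossing change of $K$ is a move of type (2) on such a sleeve. So Theorem~\ref{thm:lightbulb} is now proved for $\epsilon=0$. For $\epsilon=1$ we can only move two strands at a time, and what remains is a problem in knot theory.

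\section{Sleeve moves and crossing changes}\label{sect:crossings}

Assume in this section that $\pi$ is cyclic with generator $\kappa$, and write it additively. Call two oriented knots in $M^\circ$ {\em equivalent} if they are related by isotopies in $M^\circ$, moves on $2$-strand sleeves, and their inverses. Let $[K]$ be the equivalence class of $K$. The loop formed by an old strand and the new strand that replaces it is trivial in $\pi$, since the lifted cores are homotopic. In particular, equivalent knots represent the same element of $\pi$. All knots called $K$ below represent $\kappa$.

\begin{prop}\label{prop:crossing}
If $K'$ is obtained from $K$ by a crossing change in $M^\circ$, then $[K']=[K]$.
\end{prop}

On two strands, move (1) of Lemma~\ref{lemma:examples} is the classical $4$-move. Nakanishi's conjecture that it alone unknots every knot in $S^3$ is not needed here, because we also have move (2). We begin with the algebra that the two moves impose. One relation below is modelled on Milnor's relation for link homotopy \cite{Mil}, and the other on the $4$-move invariant of D\k abkowski and Sahi \cite{DS}.

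\begin{lemma}\label{lemma:algebra}
Let $\mu,\lambda$ be commuting elements of a finitely generated group $G$. Let $U$ be the normal closure of $\mu$, and suppose $G=U\langle\lambda\rangle$. Suppose that whenever $x,y$ are conjugates of $\mu^{\pm1}$, the element $c=xy$ commutes with all its conjugates, and $c^2$ commutes with $x$. Then $U=\langle\mu\rangle$.
\end{lemma}

\begin{proof}
Since $\lambda$ commutes with $\mu$, every conjugate of $\mu$ is a conjugate by an element of $U$. So $\mu$ generates $U/U'$, and every conjugate of $\mu$ has the form $a\mu a^{-1}$ with $a\in U'$. We must show that $U'=1$.

The group $G$ is generated by $\mu$, $\lambda$ and finitely many conjugates $x_i$ of $\mu$. The elements $c_i=\mu x_i^{-1}$ lie in $U'$, and killing them makes $G$ abelian. So their normal closure is $U'$, and $G/U'$ is abelian. Each $c_i$ has abelian normal closure. Thus $U'$ is a product of finitely many abelian normal subgroups, and is solvable.

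It remains to show that $A=U'/U''$ is zero. Let $t$ be the automorphism of $A$ given by conjugation by $\mu$. For $a\in U'$, the element $c=\mu\cdot a\mu^{-1}a^{-1}$ has class $(t-1)a$ in $A$. The $c_i$ are of this form, and the action of $G$ on $A$ commutes with $t$. Hence $A=(t-1)A$. Since $c^2$ commutes with $\mu$, we have $2(t-1)^2A=0$, so $2A=0$.

Now take $x=y=\mu$. Then $\mu^2$ commutes with $\mu^2a\mu^{-2}a^{-1}$, which gives $(t^2-1)^2A=0$. As $2A=0$, this says $(t-1)^4A=0$. So $A=0$.
\end{proof}

Fix distinct points $p,q\in K$, and let $E=M^\circ-\inter\nu K$. A {\em chord} is an embedded arc $b$ from $p$ to $q$ that consists of two fixed radial segments in $\nu K$ and an arc in $E$. By its homotopy class we mean that of the arc in $E$, relative to its endpoints. These classes are permuted simply transitively by $\pi_1(E)$, based at the end of the radial segment at $p$. The {\em label} of $b$ is the class in $\pi$ of the loop that follows $K$ from $p$ to $q$ and returns along $b$.

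Let $m\subset\inter\nu K$ be a small meridian at $q$, meeting the radial segment once. Join $K$ to $m$ by a band that follows $b$ from $p$, with any number of half twists. The band sum is the knot obtained by pushing a finger along $b$ and through $K$ at $q$. Let $\mathcal S_K(b)$ be the set of equivalence classes of all these band sums.

\begin{lemma}\label{lemma:label}
The set $\mathcal S_K(b)$ depends only on $K$ and the label of $b$.
\end{lemma}

\begin{proof}
A neighborhood of $b\cap E$ is a $2$-strand sleeve for each band sum. A generic homotopy of $b$ consists of isotopies and self-crossings, so move (2) shows that $\mathcal S_K(b)$ depends only on the homotopy class of $b$. Let $R$ be the set of $r\in\pi_1(E)$ such that
$$\mathcal S_K(grg^{-1}\cdot b)=\mathcal S_K(b)\quad\text{for all } g\in\pi_1(E)\text{ and all } b.$$
This is a normal subgroup. By move (3) it contains the exceptional loops. The extra twist in that move does no harm, since all twistings of the band are included in $\mathcal S_K(b)$.

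\medskip

{\bf Claim:} Suppose a sleeve move with support $N$, away from $p$ and $q$, changes $K$ to $K^*$. If a loop $r$ in $E-N$ is null-homotopic in $M^\circ-K^*$, then $r\in R$.

\medskip

The support $N$ is a regular neighborhood of a graph with its free ends on $K\cup\Lambda$, made from $a$ and an arc joining the two strands. So by general position, any path in $E$ with endpoints outside $N$ can be homotoped in $E$ off $N$. We can therefore represent $b$ and $b'=grg^{-1}\cdot b$ by chords missing $N$, with $b'$ obtained from $b$ by inserting the given loop $r$ along a path outside $N$. These are also chords of $K^*$, and as such they are homotopic. The sleeve move can be made on any band sum along $b$ or $b'$, since the band misses $N$. Hence
$$\mathcal S_K(b)=\mathcal S_{K^*}(b)=\mathcal S_{K^*}(b')=\mathcal S_K(b'),$$
which proves the Claim.

\medskip

Let $\mu\in\pi_1(E)$ be the meridian at $p$, and let $x,y$ be any conjugates of $\mu^{\pm1}$. Join two meridian disks of $K$ by a suitable strip, with a half twist if necessary. This gives an embedded disk that meets $K$ twice, away from $p$ and $q$, in which the loops about the two punctures represent $x$ and $y$ and the boundary represents $c=xy$. Thicken it to a sleeve. We apply the Claim to two moves on this sleeve.

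First put in two full twists. In the complement of $K^*$, the copies of $x$ in the two end disks are homotopic along a path that spirals twice around the side of the sleeve. The loop expressing this relation can be pushed out of the support. In $E$ it represents the commutator of $x$ and $c^{\pm2}$. So $[x,c^2]\in R$.

Next, given $g\in\pi_1(E)$, choose an arc $a$ from the side of the sleeve to itself so that the meridians of the sleeve at its two ends, joined along $a$, represent $c$ and $gcg^{-1}$. Pass the sleeve through itself along $a$. In a ball around $a$ this switches a crossing between two pieces of the sleeve. After the switch, the two Wirtinger meridians of the former underpass are equal. Before the switch, one is the conjugate of the other by a meridian of the overpass. Their quotient is represented by a loop in the boundary of the ball that misses the sleeve, so the Claim gives $[c,gcg^{-1}]\in R$.

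Now let $G=\pi_1(E)/R$, and let $\lambda$ be a longitude of $K$. The quotient of $G$ by the normal closure $U$ of $\mu$ is a quotient of $\pi$, so it is generated by $\lambda$. By Lemma~\ref{lemma:algebra}, $U=\langle\mu\rangle$. Two chords with the same label differ by an element of the kernel of $\pi_1(E)\to\pi$, and this kernel maps into $U$. So modulo $R$ they differ by a power of $\mu$. Finally $\mathcal S_K(\mu\cdot b)=\mathcal S_K(b)$, because spinning the foot of the band once around $K$ is an isotopy.
\end{proof}

At the singular moment of a crossing change, the knot is divided into two loops, with classes $g$ and $\kappa-g$ in $\pi$. We say that the crossing change has {\em type} $g$, and also type $\kappa-g$. Up to isotopy, the knots obtained from $K$ by a crossing change of type $g$ are exactly the band sums along chords with label $g$. (Take the short arc joining the two strands at the crossing, and slide its ends along $K$ to $p$ and $q$ in the appropriate order.)

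\begin{proof}[Proof of Proposition~\ref{prop:crossing}]
{\em Step 1: A crossing change of type $0$ preserves $[K]$.}

By Lemma~\ref{lemma:label} we may take $b$ to be a trivial chord, parallel to the arc of $K$ from $p$ to $q$. The band sums along it are the connected sums of $K$ with twist knots, namely the pretzel knots $P(1,1,j)$, where $j$ counts half twists in the band. Move (1) changes $j$ by $4$. For $j=-2,-1,0,1$ the summand is a trefoil or the unknot. A $4$-move changes three half twists to one of the opposite sign, and so removes a trefoil summand.

\medskip

{\em Step 2: All crossing changes of $K$ of a given type $g$ yield the same class.}

We must show that $\mathcal S_K(b)$ has one element. Adding a full twist to the band is a crossing change between its two edges. One of the two loops runs up the band, around $m$ and back, so this has type $0$, and Step 1 applies. Thus the class of the band sum depends at most on the orientation that it induces on $m$. A $4$-move at the clasp between $m$ and $K$ replaces it by the opposite clasp, which amounts to turning $m$ over. So the class does not depend on this orientation either.

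\medskip

{\em Step 3: This class, denoted $\theta_g[K]$, depends only on $[K]$.}

Suppose a sleeve move changes $K$ to $K^*$. Choose $p$, $q$ and a chord with label $g$ outside its support. The chord has the same label for $K^*$, and the same move relates the corresponding band sums of $K$ and $K^*$.

We now have operations $\theta_g$ on the set of classes of knots representing $\kappa$. They satisfy
$$\theta_0=\mathrm{id},\qquad \theta_g=\theta_{\kappa-g},\qquad \theta_g\circ\theta_g=\mathrm{id},$$
the last because undoing a crossing change is a crossing change of the same type.

\medskip

{\em Step 4: Every $\theta_g$ is the identity.}

Thicken a chord with label $g$ to a disk that meets $K$ twice with the same sign, and thicken the disk to a sleeve. Parametrize its strands as $\alpha(t),\beta(t)$, $t\in I$, so that both are oriented by increasing $t$. The loop that follows $K$ from $\alpha(t)$ to $\beta(t)$ and returns across the sleeve has class $g$. Choose $t_1<t_2$, and an arc $a$ outside the sleeve from level $t_2$ to level $t_1$, so that following the sleeve from $t_1$ to $t_2$ and returning along $a$ also gives the class $g$.

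Passing the sleeve through itself along $a$ preserves $[K]$. It also consists of four crossing changes, which can be made in any order. Their types are as follows:
$$\begin{array}{c|cccc}
\text{strands}&\alpha(t_1),\alpha(t_2)&\beta(t_1),\beta(t_2)&\alpha(t_2),\beta(t_1)&\alpha(t_1),\beta(t_2)\\ \hline
\text{type}&g&g&g-g&g+g
\end{array}$$
So $[K]=\theta_{2g}\theta_0\theta_g\theta_g[K]=\theta_{2g}[K]$. Hence $\theta_{2g}=\theta_{\kappa-2g}=\mathrm{id}$ for all $g$. Since $\kappa$ generates $\pi$, every element has the form $2g$ or $\kappa-2g$.
\end{proof}

Homotopic knots differ by isotopies and crossing changes, so Propositions~\ref{prop:move} and~\ref{prop:crossing} complete the proof of Theorem~\ref{thm:lightbulb}.

\section{Recovering a circle action}\label{sect:standard}

To {\em fill} a $3$-torus boundary component along a primitive class $\delta\in H_1(T^3)$ is to attach $T^2\times D^2$ by a linear map that sends $\partial D^2$ to $\delta$. The translation action of $T^3$ extends over the filling. Call $Q$ {\em linear} if it is obtained from $T^3\times I$ by filling both ends, and its circle action is that of a subgroup $S^1\subset T^3$ whose class is not, up to sign, either filling class. Such a $Q$ satisfies the assumptions of Section~\ref{sect:fishtails}, and $\pi_1(Q)$ is abelian. The orbit space $M$ is a union of two solid tori along the {\em middle torus} $(T^3/S^1)\times\{\frac12\}$, and $\Lambda$ is contained in their cores.

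\begin{thm}\label{thm:standard}
Suppose $Q$ is linear, and $K$ is a knot that is homotopic in $M^\circ$ to an essential simple closed curve in the middle torus. Let $\gamma\in H_1(\partial\nu T_K)$ be the meridian, and suppose $\gamma,\delta$ are part of a basis. Construct $X$ from $Q$ by surgery on a meridian of $T_K$, with either framing, followed by removing $\nu T_K$ and filling along $\delta$. If $X$ is simply connected, then $X$ is diffeomorphic to $S^4$.
\end{thm}

\begin{proof}
Since $\chi(Q)=0$, we have $\chi(X)=2$, so $X$ is a homotopy sphere. By van Kampen's theorem,
\begin{equation}\label{eq:pi1}
\pi_1(X)=\pi_1(Q)/\langle\delta\rangle .
\end{equation}
So $\delta$ generates $\pi_1(Q)$. Since $\delta$ is homotopic into $T_K$, the class of $K$ generates $\pi$. Theorem~\ref{thm:lightbulb} now gives a diffeomorphism $Q_\epsilon(K)\cong Q_\epsilon(K_0)$, where $K_0$ is a straight curve in the middle torus. It can be taken to preserve tubular neighborhoods of the tori, and it preserves their meridians up to sign. So, after replacing $\delta$ by its image, we may assume that $K=K_0$.

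Now $T_K$ is a free orbit of a $2$-torus $L\subset T^3$, with an invariant neighborhood $L\times D^2$. Write $\delta=\xi+b\gamma$ with $\xi\in H_1(L)$. The class $\xi$ is primitive, since $\gamma,\delta$ are part of a basis. Let the corresponding circle in $L$ act on $Q-\inter\nu T_K$. Choose coordinates $(x,y,z)\in S^1\times S^1\times D^2$ on the filling so that the first circle is $\gamma$ and $\partial D^2$ is $\delta$. The action extends over the filling by
$$t\cdot(x,y,z)=(t^{-b}x,\,y,\,tz).$$

We obtain $X$ from the filled manifold by surgery on a copy of $\gamma$, and this is isotopic to the invariant circle $C=S^1\times\{1\}\times\{0\}$. The two framings of $C$ are given by the normal coordinates $(y,z)$ and $(y,xz)$. With either choice, the action on a neighborhood $S^1\times B^3$ of $C$ is the product of a rotation of $S^1$ and a rotation of $B^3$. It therefore extends over $D^2\times S^2$. So $X$ has an effective circle action, and Theorem~\ref{thm:FP} applies.
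\end{proof}

\section{Could Miyazawa's spheres be exotic?}\label{sect:miyazawa}

We recall Litherland's twist-roll spinning \cite{Li}, in a form similar to that used in \cite{Pl} and \cite{HKM}. Let $K\subset S^3$ be a knot with tubular neighborhood $V$, exterior $E$, meridian $\mu$ and preferred longitude $\lambda$. Let $\phi$ be the diffeomorphism of $S^3$, supported in a collar of $\partial E$ in $E$, that translates the parallel tori once around the loop $m\mu+n\lambda$ as the collar is crossed. The mapping torus of $\phi$ contains $S^1\times K$. Choose a point $*\in K$ and do surgery of pairs on $S^1\times\{*\}$ with the product framing. The result is $(S^4,\tau^m\rho^nK)$. Let $\Sigma_d(\tau^m\rho^nK)$ denote the $d$-fold cyclic branched cover.

\begin{thm}\label{thm:covers}
Suppose $p/q$ surgery on $K\subset S^3$ is a lens space, where $p$ and $q$ are coprime. If $m\equiv p\pmod d$, then $\Sigma_d(\tau^m\rho^qK)$ is diffeomorphic to $S^4$.
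\end{thm}

\begin{proof}
The map $\phi|E$ is isotopic to the identity by an isotopy that translates $\partial E$. So the mapping torus of $\phi$ is $(S^1\times E)\cup(S^1\times V)$. Let $s$ be the circle factor of $S^1\times E$, suitably oriented. The gluing preserves $\mu$ and $\lambda$, and sends the circle factor of $S^1\times V$ to
$$\sigma=s+m\mu+q\lambda.$$

Over $S^1\times E$, the branched cover is the cover $W$ given by the homomorphism to $\Z/d$ with $\mu\mapsto1$ and $\lambda,\sigma\mapsto0$. So $H_1(\partial W)$ has basis $\delta=d\mu$, $\lambda$, $\sigma$. Let $\tilde V$ be the solid torus that covers $V$, branched along its core. The piece $D^2\times S^2$ added in the surgery is covered by another $D^2\times S^2$. Thus $X=\Sigma_d(\tau^m\rho^qK)$ is obtained by filling $W$ along $\delta$ with $S^1\times\tilde V$, and then doing surgery on $S^1\times\{*\}$. Put
$$\gamma=s+p\mu+q\lambda=\sigma+\tfrac{p-m}{d}\,\delta.$$
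Then $\gamma,\delta$ are part of a basis of $H_1(\partial W)$, and the surgery circle is isotopic to a copy of $\gamma$ in a collar of $\partial W$.

Let $Q_0$ be $S^1\times E$ filled along $\gamma$. Since $s,\gamma$ are part of a basis, rotation of the first factor extends to a free action on $Q_0$. The orbit space is the lens space $S^3_{p/q}(K)$. Circle bundles over a solid torus are trivial, so a principal circle bundle over a lens space is linear. In particular $\pi_1(Q_0)$ is abelian, so it is $\langle s,\mu\rangle/(s+p\mu)\cong\Z$, generated by $\mu$.

Let $Q$ be $W$ filled along $\gamma$. This is the $d$-fold unbranched cover of $Q_0$. It is a principal circle bundle over a finite cover $M$ of the lens space, so it too is linear, and $M^\circ=M$. The core of the filling is the torus over a knot in $M$, and its meridian is $\gamma$. Every loop in $M$ is homotopic to some multiple $j$ of the core of a Heegaard solid torus, and hence to the $(j,1)$ curve in the middle torus. Finally, $\pi_1(Q)$ is generated by $d\mu=\delta$, so $X$ is simply connected by (\ref{eq:pi1}). Theorem~\ref{thm:standard} completes the proof.
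\end{proof}

\begin{cor}\label{cor:miyazawa}
Let $P$ be the $(-2,3,7)$ pretzel knot. For every integer $m$, $\Sigma_2(\tau^m\rho P)$ is diffeomorphic to $S^4$. In particular, so is the double cover of $S^4$ branched along any connected sum of copies of $\rho P$.
\end{cor}

\begin{proof}
Both $18$ and $19$ surgery on $P$ are lens spaces \cite{FS}; see also \cite{HKM}. One of these numbers has the parity of $m$. The double branched cover of a connected sum is the connected sum of the covers.
\end{proof}

So the involutions of \cite[Theorem 1.7]{Mi} all act on the standard $4$-sphere. The use of the lens space surgery follows Teragaito and \cite{HKM}, where the case $d=2$, $q=1$, $m\equiv p\pmod4$ of Theorem~\ref{thm:covers} appears. The gain here is that we never need to know the framing of the surgery on $\gamma$.

\section{Fibered $2$-knots with finite commutator subgroup}\label{sect:prism}

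Fix an odd integer $n>1$. Suppose a homotopy $4$-sphere contains a fibered $2$-knot whose fiber has fundamental group $Q_8\times\Z/n$. Surgery on the knot gives an orientable bundle $W$ over $S^1$, with $H_1(W)=\Z$, whose closed fiber $Y$ has this same group. The homotopy sphere is recovered by surgery on a section of $W$. We first check that only the framing of this surgery is in doubt; compare \cite{PS}.

Write $SO(4)=(S^3\times S^3)/\pm(1,1)$, with $S^3$ the unit quaternions. Let $C_n\subset S^1$ be the $n$-th roots of unity, and let $\omega=(1+\qi+\qj+\qk)/2$. Then $\omega^3=-1$, and conjugation by $\omega$ sends $\qi\mapsto\qj\mapsto\qk\mapsto\qi$. The group $\Gamma=Q_8\times C_n$ injects into $SO(4)$.

\begin{lemma}\label{lemma:unique}
Up to diffeomorphism, there is at most one pair consisting of such a bundle $W$ and a section.
\end{lemma}

\begin{proof}
By geometrization and the classification of spherical space forms, $Y\cong S^3/\Gamma$. Every diffeomorphism of a spherical space form is isotopic to an isometry \cite{Mc}. The normalizer of $\Gamma$ in $SO(4)$ is the image of $O^*\times(S^1\cup S^1\qj)$, where $O^*$ is the binary octahedral group. So the group of components of the orientation-preserving isometry group of $Y$ is $GL_2(\Z/2)\times\{\pm1\}$, acting in the evident way on $H_1(Y)=(\Z/2)^2\oplus\Z/n$. Since $H_1(W)=\Z$, the monodromy minus the identity is invertible on $H_1(Y)$. So its first coordinate has order $3$ and its second is $-1$. Such elements are all conjugate, and we may take the monodromy to be $(\omega,\qj)$.

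Thus $W$ is the quotient of $S^3\times\R$ by the group generated by $\Gamma$ and by $(\omega,\qj)$ combined with a unit translation. A section is determined up to isotopy by an element of the coset $Q_8\omega\times C_n\qj$, and conjugate elements give isotopic circles. The eight elements of $Q_8\omega$ are the four $Q_8$-conjugates of $\omega$ and their negatives. Since $n$ is odd, every element of $C_n\qj$ is $C_n$-conjugate to $\qj$. So every section is represented by $(\pm\omega,\qj)$. The isometry $(1,\qi)$ commutes with $\Gamma$ and conjugates $(\omega,\qj)$ to $(\omega,-\qj)=(-\omega,\qj)$. It therefore descends to a diffeomorphism of $W$ that exchanges the two possibilities.
\end{proof}

\begin{thm}\label{thm:prism}
For every odd $n>1$, there is a fibered $2$-knot in $S^4$ whose fiber has fundamental group $Q_8\times\Z/n$. Every homotopy $4$-sphere that contains such a knot is diffeomorphic to $S^4$.
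\end{thm}

\begin{proof}
We build $W$ and its section in a form to which Theorem~\ref{thm:standard} applies. Choose the integer $k$ with $n=|4k+3|$.

Let $L_x\cup L_y\cup L_z\subset S^3$ be the alternating chain of three unknots, that is, the $(2,2,2)$ pretzel link. Any two of its components form a Hopf link. Let $E$ be its exterior. In the symmetric six-crossing diagram each component has an outer and an inner arc. Let $x,y,z$ be the Wirtinger generators of the outer arcs and $x',y',z'$ those of the inner arcs. With suitable orientations, the two crossings of $L_x$ with $L_y$ give $y'=x^{-1}yx$ and $x'=y'xy'^{-1}$. The other relations follow by cyclic permutation. Hence
$$\pi_1(E)=\langle x,y,z\mid [x,\ell_x],\ [y,\ell_y],\ [z,\ell_z]\rangle,$$
where
$$\ell_x=zx^{-1}y,\qquad \ell_y=xy^{-1}z,\qquad \ell_z=yz^{-1}x$$
are longitudes (not the preferred ones). We fill the three boundary components of $S^1\times E$ in turn. As usual, $s$ denotes the central class of the circle factor.

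\medskip

{\em Step 1: The fillings.}

At $L_z$, fill along $\delta=\ell_zz^2$. Put $u=xz$. The new relation says $y=z^{-1}u^{-1}z$, and it implies $[z,\ell_z]=1$. At $L_x$, fill along $x^2s^{-1}$. The group is now generated by $x$ and $u$, with $s=x^2$ central. Put
$$x_i=u^ixu^{-i},\qquad p_i=x_{i+1}x_i^{-1},\qquad h=p_0^2.$$
Write $\equiv$ for equality up to a power of $s$. Substituting $x^{-1}\equiv x$ and $z\equiv xu$ gives
$$\ell_x\equiv x_0x_1x_0x_{-1},\qquad zyz^{-1}=u^{-1},\qquad z\ell_yz^{-1}\equiv(x_0x_1)^2u^2\equiv h^{-1}u^2 .$$
So the relation $[y,\ell_y]=1$ says that $u$ commutes with $h$. The relation $[x,\ell_x]=1$ can be rewritten as $(x_1x_0)^2=(x_0x_{-1})^2$, which says the same thing. The formulas also show that the remaining boundary component has a basis that maps, after conjugation by $z$, to $u,h,s$, with $s$ the circle factor. Fill it along $u^3h^ks^{-1}$, and call the resulting closed manifold $W$. Then
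$$G=\pi_1(W)=\langle x,u\mid [x^2,u],\ [u,h],\ u^3h^k=x^2\rangle .$$
Its abelianization is $\Z$, with $x\mapsto3$, $u\mapsto2$, $s\mapsto6$ and $z\mapsto-1$.

\medskip

{\em Step 2: The commutator subgroup of $G$ is $Q_8\times\Z/n$.}

Since $u$ commutes with $h$, we have $p_i^2=h$ for all $i$. Since $u^3\equiv h^{-k}$, we have $p_{i+3}=p_i$. Conjugation by $x$ inverts $p_0$ and $p_{-1}$, and hence $h$. So $x_3=h^{-k}xh^k=h^{-2k}x$, that is,
$$p_2p_1p_0=h^{-2k}.$$
The subgroup generated by all the $p_i$ is therefore generated by $p_0$ and $p_{-1}=p_2$. It is invariant under $u$ and $x$, and is generated by conjugates of $p_0=[u,x]$. So it is $G'$.

The element $h$ is central in $G'$. The quotient $G'/\langle h\rangle$ is generated by three elements of order at most $2$ with trivial product, so it has order at most $4$. Moreover
$$[p_1,p_0]=(p_1p_0)^2h^{-2}=(p_2^{-1}h^{-2k})^2h^{-2}=h^{-4k-3}.$$
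This commutator is central in $G'$, so its square is $[p_1^2,p_0]=1$. Hence $h^{2n}=1$, and $|G'|\le8n$.

On the other hand, let $\zeta=(-1)^{k+1}e^{2\pi\qi/n}$, and consider the assignment
$$x\mapsto(\qi,\qj),\qquad u\mapsto(\omega,\zeta).$$
It sends $p_0$ to $(\qk,\zeta^2)$, $p_1$ to $(\qi,\zeta^2)$ and $h$ to $(-1,\zeta^4)$. The last commutes with the image of $u$, and both $x^2$ and $u^3h^k$ go to $\pm(1,1)$. So we have a homomorphism $G\to SO(4)$. The images of $p_0$ and $p_1$ generate $\Gamma$, which has order $8n$. Thus $G'\cong\Gamma$.

\medskip

{\em Step 3: $W$ is the bundle of Lemma~\ref{lemma:unique}, and $z$ is isotopic to a section.}

The circle action on $S^1\times E$ extends to $W$. Average a closed $1$-form representing a generator of $H^1(W;\Z)$ over this action. The result takes a constant value on the generating vector field, and the constant is nonzero because $s\mapsto6$. So the form defines a fibration $W\to S^1$, whose fiber is connected and has fundamental group $G'$. Since $z$ generates $H_1(W)$, it is homotopic, hence isotopic, to a section.

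\medskip

{\em Step 4: Both surgeries on $z$ yield $S^4$.}

Let $X$ be the result of either surgery. Setting $z=1$ in $G$ gives $u=x$, $h=1$ and $x^3=x^2$. So $X$ is simply connected.

Let $Q$ be obtained from $S^1\times E$ by the same fillings at $L_x$ and $L_y$, but the filling along $z$ at $L_z$. Since $L_x\cup L_y$ is a Hopf link, $Q$ is $T^3\times I$ with both ends filled. Neither filling class is $\pm s$, so $Q$ is linear. The knot $K=L_z$ has linking number $\pm1$ with each of $L_x$ and $L_y$. So it is homotopic in their exterior, and therefore in $M^\circ$, to an essential simple closed curve in the middle torus. The meridian of $T_K$ is $z$, and $z,\delta$ are part of a basis. Thus $X$ is exactly the manifold of Theorem~\ref{thm:standard}, and $X\cong S^4$.

\medskip

The belt sphere of the surgery on $z$ is a fibered $2$-knot of the required kind. By Lemma~\ref{lemma:unique}, any homotopy sphere containing such a knot is one of the two manifolds $X$.
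\end{proof}

In particular, the Gluck twists on these knots are standard. We also obtain the realization statement:

\begin{cor}\label{cor:groups}
Every $2$-knot group with finite commutator subgroup is the group of a smooth fibered $2$-knot in the standard $S^4$.
\end{cor}

\begin{proof}
By the results of Hillman and Yoshikawa \cite[Chapter 15]{Hi}, \cite{Yo}, there are two possibilities for such a group. Either it is the group of an $m$-twist-spun knot with $m\neq0$, or it is the unique $2$-knot group with commutator subgroup $Q_8\times\Z/n$ for some odd $n>1$. In the first case the knot is fibered, by Zeeman \cite{Ze}. The second case is Theorem~\ref{thm:prism}.
\end{proof}

Both applications depend on an accident of $3$-dimensional topology: the pretzel knot has a lens space surgery, and the chain link has a filling that is $T^2\times I$. This is what makes $\pi$ cyclic and generated by $K$, as needed in Lemma~\ref{lemma:label} and in the last step of Proposition~\ref{prop:crossing}. Our argument says nothing when there is no such filling, which suggests the following.

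\bigskip

{\em Question:} Is every simply connected cyclic branched cover of a twist-roll spun knot diffeomorphic to $S^4$?

\end{document}
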